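# A Gleason theorem for symplectic quasi-states

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spectral invariants of Hamiltonian paths give rise to symplectic quasi-states: monotone functionals that are linear on Poisson commuting functions but need not be linear. We study all such functionals, assuming no invariance and no relation to Floer theory. We prove that every symplectic quasi-state on $\mathbb R^{2n}$, $n\ge2$, is a probability measure. This is the analogue in classical mechanics of Gleason's theorem. It follows from a structure theorem valid on every symplectic manifold of dimension at least four: a quasi-state is the sum of a measure and a quasi-linear part that is Hamiltonian invariant on functions of action variables. Thus on these functions, and up to a measure, the Hamiltonian invariance enjoyed by spectral invariants is forced by monotonicity and quasi-linearity alone.

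**Contents**

§1. Introduction and the main results
§2. The linear part of a quasi-integral
§3. The first variation
§4. Torus actions and flux distributions
§5. Vanishing of the flux
  5.1. Overview of the argument
  5.2. Small rotations
  5.3. Free circle orbits
  5.4. General torus actions
§6. Proofs of the main theorems
§7. Remarks on the hypotheses

## §1. Introduction and the main results

On a closed symplectic manifold, Oh [Oh] attached a mini-max value $\rho(H;a)$ of the action functional to each Hamiltonian $H$ and each non-zero quantum cohomology class $a$. He listed the axioms satisfied by $\rho$ and asked whether they characterize it. Entov and Polterovich [EP1, EP2] then found that if $a$ is the unit of a field summand of the quantum cohomology, the functional given on normalized functions by
$$\zeta(F)=\lim_{k\to\infty}\frac1k\,\rho(-kF;a),\qquad \zeta(F+c)=\zeta(F)+c,\tag{1.1}$$
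is monotone and is linear on every Poisson commutative subspace. Yet it is not linear.

Nothing of this kind exists in quantum mechanics. By Gleason's theorem [Gl], a normal positive functional that is linear on commuting observables is linear, provided the Hilbert space has dimension at least three. For this reason the existence of (1.1) was named an *anti-Gleason phenomenon* in [EPZ].

Non-linear functionals of this type come from two sources. In dimension two there are the topological constructions of Aarnes [Aa] (see [EP2, §8]). These exist already on $\mathbb R^2$ and need not be invariant under any Hamiltonian flow. In higher dimensions the examples in the literature come from Floer theory [EP2, Us, Bo, FOOO, PS], and they are Hamiltonian invariant. This leaves two basic questions. Are there soft, local constructions in higher dimensions? Does $\mathbb R^{2n}$ carry any non-linear example when $n\ge2$? We refer to [En, PR] for the background.

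The closest earlier result that we know is due to Dickstein and Zapolsky [DZ]. They proved that one construction of Aarnes gives no non-linear example in dimension at least four. Gleason-type theorems for finite dimensional Lie algebras were proved in [EP3, BH]. In this paper we treat arbitrary functionals on the full Poisson algebra.

**Definition 1.1.** Let $(M,\omega)$ be a symplectic manifold without boundary. A map $\zeta:C_c^\infty(M)\to\mathbb R$ is a *quasi-integral* if it has the following properties.

1. **(Monotonicity)** $F\le G$ implies $\zeta(F)\le\zeta(G)$.
2. **(Quasi-linearity)** $\{F,G\}=0$ implies $\zeta(sF+tG)=s\zeta(F)+t\zeta(G)$ for all $s,t\in\mathbb R$.

It is a *symplectic quasi-state* if in addition $\sup\{\zeta(F)\mid 0\le F\le1\}=1$.

Every positive Radon measure $m$ is a quasi-integral, and we write $m(F)=\int F\,dm$. We say that $\zeta$ *dominates* $m$ if $m(F)\le\zeta(F)$ for all $F\ge0$.

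**Definition 1.2.** A function $F\in C_c^\infty(M)$ is of *torus type* if every point of $M$ lies in an open set that carries a Hamiltonian torus action and on which $F$ is a smooth function of the moment map. The trivial torus is allowed.

Examples are radial functions on Darboux balls, compactly supported functions of the action variables near a Lagrangian torus, and functions of the moment map of any Hamiltonian torus action on a closed manifold.

In §2 we split off the largest measure dominated by a quasi-integral. In §§3 and 4 we differentiate the remainder along Hamiltonian flows, and in §5 we show that this derivative vanishes on functions of torus type. The outcome is the following theorem.

**Theorem I.** *Let $\dim M\ge4$ and let $\zeta$ be a quasi-integral on $M$. There is a largest measure $m$ dominated by $\zeta$. The difference $\zeta_0=\zeta-m$ is a quasi-integral, and*
$$\zeta_0(F\circ\phi)=\zeta_0(F)\tag{1.2}$$
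*for every $F$ of torus type and every compactly supported Hamiltonian diffeomorphism $\phi$.*

In §6 we deduce our main result.

**Theorem II (Gleason theorem).** *For $n\ge2$, every symplectic quasi-state on $\mathbb R^{2n}$ is integration against a probability measure. The same holds on $N\times\mathbb C$ for every symplectic manifold $N$ of positive dimension.*

Non-linear quasi-states do exist on closed manifolds, but Theorem I restricts all of them. A quasi-state on a closed manifold is called *dispersion free* if $\zeta(F^2)=\zeta(F)^2$ for all $F$.

**Theorem III.** *Let $M$ be closed, $\dim M\ge4$, and let $\zeta=m+\zeta_0$ be a symplectic quasi-state on $M$.*

1. **(Local linearity)** *If a Darboux ball $B$ has $k$ pairwise disjoint Hamiltonian images, then $|\zeta(F)-m(F)|\le\|F\|/k$ for every $F$ supported in $B$.*
2. **(No local examples)** *If $\zeta(F)=1$ for some $0\le F\le1$ supported in a displaceable Darboux ball, then $\zeta=m$.*
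3. **(Vanishing)** *If $\zeta$ is dispersion free and is not evaluation at a point, then $m=0$, and $\zeta$ vanishes on all functions supported in a displaceable Darboux ball.*
4. **(Uniqueness)** *If $\zeta$ is as in (3) and $M$ is toric with moment map $\mu$, there is a non-displaceable fiber $\mu^{-1}(y)$ such that $\zeta(f\circ\mu\circ\phi)=f(y)$ for all smooth $f$ and all Hamiltonian $\phi$. On $\mathbb CP^n$ the point $y$ is the barycenter of the simplex, so $\zeta$ agrees with (1.1) on all these functions.*

Part (4) answers a homogenized form of Oh's question on this class of functions, with no invariance axiom assumed. We do not prove that (1.2) holds for *every* function on a closed manifold. We return to this question in §7.

**Convention.**

1. We define $X_H$ by $\omega(X_H,\cdot)=dH$, denote its flow by $\phi_H^t$, and put $\{F,H\}=dF(X_H)$.
2. The uniform norm is denoted by $\|\cdot\|$, and $\dim M=2n$.
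3. A *Darboux ball* is the image of a closed round ball under a symplectic embedding of a neighborhood of that ball.
4. A *cut-off for a compact set* $L$ is a function in $C_c^\infty(M)$ with values in $[0,1]$ that equals $1$ near $L$.

## §2. The linear part of a quasi-integral

Let $F,G$ be supported in a compact set $L$, and let $\kappa$ be a cut-off for $L$. Then $F\le G+\|F-G\|\kappa$, and $\kappa$ commutes with $G$. By symmetry,
$$|\zeta(F)-\zeta(G)|\le\zeta(\kappa)\,\|F-G\|.\tag{2.1}$$

We call $\zeta$ *proper* if it dominates no non-zero measure. The following decomposition is modelled on that of Grubb and LaBerge [GL] for quasi-measures.

**Proposition 2.1.** *Every quasi-integral $\zeta$ dominates a largest measure $m$, and $\zeta-m$ is a proper quasi-integral.*

*Proof.* Suppose that $\zeta$ dominates $m_1$ and $m_2$. Their least upper bound has the form $m_1|_{A_1}+m_2|_{A_2}$ for a Borel partition $M=A_1\sqcup A_2$. Choose compact sets $L_i\subset A_i$ and cut-offs $\chi_i$ for $L_i$ with disjoint supports. For $F\ge0$,
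$$\zeta(F)\ge\zeta(\chi_1F)+\zeta(\chi_2F)\ge\int_{L_1}F\,dm_1+\int_{L_2}F\,dm_2 .$$
By inner regularity, $\zeta$ dominates the least upper bound. So the dominated measures form a directed family, and its supremum $m$ is the largest dominated measure.

Clearly $\zeta-m$ is quasi-linear. To prove monotonicity, let $F\le G$ be supported in $L$, let $\kappa$ be a cut-off for $L$, and fix $\epsilon>0$. Choose a smooth staircase function $\beta:\mathbb R\to\mathbb R$ with $\beta(0)=0$ and $|\beta(t)-t|\le\epsilon$. We require $\beta$ to be locally constant outside a closed set $Z$ with $m(L\cap F^{-1}(Z))<\epsilon$. This is achieved by placing the steps in short intervals around points that are not atoms of $F_*(m|_L)$.

Next choose $\chi\in C_c^\infty(M\setminus F^{-1}(Z))$ with $0\le\chi\le1$ and $m(L\setminus\{\chi=1\})<2\epsilon$. The function $R=\chi(G-F)\ge0$ commutes with $\beta(F)$. Using (2.1) twice, we get
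$$\zeta(G)\ge\zeta(F+R)\ge\zeta(\beta(F))+\zeta(R)-\epsilon\zeta(\kappa)\ge\zeta(F)+m(R)-2\epsilon\zeta(\kappa).$$
Letting $\epsilon\to0$ gives $\zeta(G)-\zeta(F)\ge m(G-F)$.

Finally, if $\zeta-m$ dominates $m'$, then $\zeta$ dominates $m+m'$, and so $m'=0$. ∎

Fix a smooth function $g:\mathbb R\to[0,1]$ with $g(0)=1$ and $g=0$ on $[1,\infty)$. In a Darboux chart with coordinate $z\in\mathbb C^n$, put
$$G_{x,\epsilon}(z)=g\big(|z-x|^2/\epsilon^2\big),\qquad u_\epsilon(x)=\epsilon^{-2n}\zeta(G_{x,\epsilon}).\tag{2.2}$$

**Lemma 2.2.** *If $\zeta$ is proper, then $u_\epsilon\to0$ in the sense of distributions on the chart as $\epsilon\to0$.*

*Proof.* Let $\varphi\ge0$ be a test function on the chart and $\kappa$ a cut-off for its support. When $x$ runs over a translate of the lattice $3\epsilon\mathbb Z^{2n}$, the functions $G_{x,\epsilon}$ have disjoint supports. For small $\epsilon$ we have $\sum_x\varphi(x)G_{x,\epsilon}\le\varphi+C\epsilon\kappa$. Apply $\zeta$ and average over the translates of the lattice. This gives
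$$3^{-2n}\int\varphi\,u_\epsilon\,dx\le\zeta(\varphi)+C\epsilon\zeta(\kappa).$$
So the positive measures $u_\epsilon\,dx$ are locally bounded, and every weak limit $\nu$ satisfies $3^{-2n}\nu(\varphi)\le\zeta(\varphi)$. For any cut-off $\theta$ supported in the chart, $\zeta$ therefore dominates $3^{-2n}\theta\nu$. Hence $\nu=0$. ∎

## §3. The first variation

We would like to differentiate $\zeta(F\circ\phi_H^t)$ at $t=0$, but $\zeta$ is only Lipschitz. As in the theory of generalized gradients [Cl], we first average and then pass to a limit. It is essential that the same averaging is used for all $F$.

Fix a complete Riemannian metric on $M$. Choose finite rank linear operators $\pi_k$ on $C_c^\infty(M)$ such that $\pi_kH\to H$ in $C^1$ for every $H$. A partition of unity and partial Fourier sums in charts provide such operators. Let $\mathcal H_k$ be the image of $\pi_k$.

For $S\in\mathcal H_k$ write $\Phi_S=\phi_S^1$. For $R\in\mathcal H_k$ the variation of constants formula gives
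$$\frac d{dh}\Big|_{h=0}F\circ\Phi_{S+hR}=\{F,R_S\}\circ\Phi_S,\qquad R_S=\int_0^1R\circ\phi_S^{-s}\,ds.\tag{3.1}$$
Choose a smooth probability density $\sigma_k$ on $\mathcal H_k$ with small compact support near $0$. We require that for $S\in\operatorname{supp}\sigma_k$ the map $\Phi_S$ moves points by at most $1/k$, and that $\|R_S-R\|_{C^1}\le\|R\|_{C^1}/k$ for all $R\in\mathcal H_k$.

With $R=\pi_kH$, define
$$\zeta_k(F)=\int\zeta(F\circ\Phi_S)\,\sigma_k(S)\,dS,$$
$$D_k(F,H)=\frac d{dh}\Big|_{h=0}\int\zeta(F\circ\Phi_{S+hR})\,\sigma_k(S)\,dS=-\int\zeta(F\circ\Phi_S)\,\partial_R\sigma_k(S)\,dS .$$
Each $\zeta_k$ is a quasi-integral, and $\zeta_k(F)\to\zeta(F)$ by (2.1). The last expression shows that $D_k$ is linear in $H$ and quasi-linear in $F$.

By (3.1),
$$\big\|F\circ\Phi_{S+hR}-(F+h\{F,H\})\circ\Phi_S\big\|\le|h|\,\|\{F,R_S-H\}\|+O(h^2).$$
For small $h$ these functions are supported in a compact set independent of $k$. Hence (2.1) gives
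$$\limsup_{h\to0}\Big|D_k(F,H)-\frac{\zeta_k(F+h\{F,H\})-\zeta_k(F)}h\Big|\le\delta_k,\qquad\delta_k\to0.\tag{3.2}$$
For fixed $H$, the same $\delta_k$ works for any $C^1$-bounded family of functions $F$ supported in a fixed compact set. On such a family $D_k(F,H)$ is bounded independently of $k$.

Now let $F_t=F\circ\phi_H^t$. Since $F_{t+h}=F_t+h\{F_t,H\}+O(h^2)$, the derivative of the Lipschitz function $t\mapsto\zeta_k(F_t)$ lies within $\delta_k$ of $D_k(F_t,H)$ almost everywhere. Therefore
$$\zeta(F\circ\phi_H^1)-\zeta(F)=\lim_{k\to\infty}\int_0^1D_k(F_t,H)\,dt.\tag{3.3}$$

**Definition 3.1.** A *first variation* of $\zeta$ is the pointwise limit $D$ of the sequence $D_k$ along a free ultrafilter on $\mathbb N$.

**Lemma 3.2.** *A first variation $D$ has the following properties.*

1. *$D(F,H)$ is linear in $H$ and quasi-linear in $F$.*
2. *If $|\{F,H\}|\le\chi$, where $\chi\in C_c^\infty(M)$ commutes with $F$, then $|D(F,H)|\le\zeta(\chi)$. In particular $D(F,H)=0$ if $\{F,H\}=0$.*
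3. *Let $\mathbf F=(F_1,\dots,F_l)$ be pairwise commuting functions in $C_c^\infty(M)$, and let $f\in C^\infty(\mathbb R^l)$ with $f(0)=0$. Then*
$$D(f(\mathbf F),H)=\sum_iD\big(F_i,\ \partial_if(\mathbf F)\,H\big).$$

*Proof.* Property (1) is inherited from $D_k$. For (2) and $h>0$ we have
$$\zeta_k(F+h\{F,H\})\le\zeta_k(F+h\chi)=\zeta_k(F)+h\zeta_k(\chi).$$
So (3.2) gives $D(F,H)\le\zeta(\chi)$. Then replace $H$ by $-H$.

For (3), let $\kappa$ be a cut-off for the union of the supports of the $F_i$. Take a finite partition of unity $\{\beta_j\}$ near $\mathbf F(M)\cup\{0\}$, with $\beta_j$ supported within $\epsilon$ of a point $y_j$. Put
$$H_j=\beta_j(\mathbf F)H,\qquad c_{ij}=\partial_if(y_j),\qquad\chi_j=\beta_j(\mathbf F)\kappa .$$
The brackets
$$\Big\{f(\mathbf F)-\sum_ic_{ij}F_i,\ H_j\Big\}\qquad\text{and}\qquad\big\{F_i,\ (\partial_if(\mathbf F)-c_{ij})H_j\big\}$$
are bounded in absolute value by $C\epsilon\chi_j$, with $C$ independent of $j$ and $\epsilon$. The $\chi_j$ commute with each other and with all functions of $\mathbf F$. By (1) and (2), the two sides of the asserted identity differ by at most
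$$(l+1)C\epsilon\sum_j\zeta(\chi_j)=(l+1)C\epsilon\,\zeta(\kappa).$$
Let $\epsilon\to0$. ∎

## §4. Torus actions and flux distributions

Fix a first variation $D$. We call a smooth function $P$ on an open set $U\subset M$ *quasi-periodic* if its flow is a one-parameter subgroup of a Hamiltonian torus action on $U$. Let $K\in C_c^\infty(U)$. By averaging, there is a cut-off $\chi\in C_c^\infty(U)$ for $\operatorname{supp}K$ with $\{\chi,P\}=0$.

**Definition 4.1.** The *flux* of $P$ is $\alpha_P(K)=D(\chi P,K)$.

This does not depend on $\chi$. Indeed, let $\chi'$ be another choice. Both cut-offs are invariant under the torus $T'$ obtained as the closure of the flow of $P$. So there is a $T'$-invariant cut-off $\chi''$ for $\operatorname{supp}K$, supported in the interior of $\{\chi=\chi'=1\}$. The functions $\chi''P$ and $(\chi-\chi'')P$ commute, and the second one vanishes near $\operatorname{supp}K$. Hence $D(\chi P,K)=D(\chi''P,K)$, and likewise for $\chi'$.

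It follows that $\alpha_P$ is compatible with restriction to $T'$-invariant open subsets. If $\kappa$ is a cut-off for $\operatorname{supp}\chi$, Lemma 3.2 (2) gives
$$|\alpha_P(K)|\le\zeta(\kappa)\,\|\{P,K\}\|.\tag{4.1}$$
Thus $\alpha_P$ is a distribution on $U$.

**Lemma 4.2.** *Let $\mathbf P=(P_1,\dots,P_l)$ be the moment map of a torus action on $U$, and let $K\in C_c^\infty(U)$.*

1. *For $P=c+\sum\xi_iP_i$ we have $\alpha_P=\sum\xi_i\alpha_{P_i}$. Moreover $\alpha_P(K)=0$ if $\{P,K\}=0$.*
2. *If $F\in C_c^\infty(M)$ equals $f(\mathbf P)$ on $U$, then $D(F,K)=\sum_i\alpha_{P_i}(\partial_if(\mathbf P)K)$.*
3. *$\alpha_{P_1}(\{P_2,K\})=\alpha_{P_2}(\{P_1,K\})$.*

*Proof.* Let $\chi$ be a torus invariant cut-off for $\operatorname{supp}K$, supported in $U$. The functions $\chi$ and $\chi P_i$ all commute, and $D(\chi,K)=0$. Together with (4.1), this gives (1).

For (2), note that $\chi F$ commutes with $(1-\chi)F$, which vanishes near $\operatorname{supp}K$. So $D(F,K)=D(\chi F,K)$. Take an invariant cut-off $\tilde\chi\in C_c^\infty(U)$ for $\operatorname{supp}\chi$, and apply Lemma 3.2 (3) to
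$$\chi F=\chi\cdot f(\tilde\chi P_1,\dots,\tilde\chi P_l).$$
The term belonging to $\chi$ vanishes, because $\chi$ is constant near $\operatorname{supp}K$. The other terms give (2).

For (3), extend the distributions complex linearly and expand $K$ in its Fourier series under the torus action. The series converges in $C_c^\infty(U)$. So we may assume that $\{P_j,K\}=\sqrt{-1}\,\lambda_jK$ with $\lambda_j\in\mathbb R$. Then $K$ commutes with $\lambda_2P_1-\lambda_1P_2$. By (1) we get $\lambda_2\alpha_{P_1}(K)=\lambda_1\alpha_{P_2}(K)$, which is (3). ∎

## §5. Vanishing of the flux

Throughout this section $n\ge2$, $\zeta$ is proper, and $D$ is any first variation of $\zeta$.

### 5.1. Overview of the argument

For a measure $m$ one has $\alpha_P=X_Pm$. For the rotation generated by $|z-a|^2$, this is linear in $z-a$, and the coefficients are the first derivatives of $m$.

We show that quasi-linearity forces nearly the same form in general, because $|z-a|^2$ splits into commuting summands in every unitary frame. The linear coefficient then turns out to be a limit of the gradients of the densities $u_\epsilon$. These tend to zero because $\zeta$ is proper. Hence small rotations have no flux.

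A long closed orbit is handled next. Its Hamiltonian commutes with the small rotations around the orbit, and Lemma 4.2 (3) transfers the vanishing to it. Both steps use $n\ge2$.

### 5.2. Small rotations

We start with an elementary lemma on orthogonally additive functions, in the spirit of [Gl, EP3]. Write $B(r)$ for the open ball of radius $r$ about $0\in\mathbb C^n$, and $\Delta_sf(a)=f(a+s)-f(a)$. Orthogonality always refers to the Hermitian product.

**Lemma 5.1.** *Let $n\ge2$ and let $f:B(r)\to\mathbb R$ be bounded. Suppose that $\Delta_s\Delta_tf(a)=0$ whenever $s\perp t$ and the four points involved lie in $B(r)$. Then on $B(r/10)$ we have $f(a)=f(0)+\ell(a)+c|a|^2$, with $\ell$ real linear and $c\in\mathbb R$.*

*Proof.* Let $a,s,t,u\in B(r/10)$ with $s\ne0$. Put $e=s/|s|$ and choose a unit vector $e'\perp e$. Let $\lambda e$ and $\mu e$ be the projections of $t$ and $u$ to $\mathbb Ce$. The function $\Delta_sf$ is unchanged by translations orthogonal to $s$. Hence
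$$\Delta_t\Delta_u\Delta_sf(a)=\Delta_{\lambda(e+e')}\Delta_{\mu(e-e')}\Delta_sf(a)=0,$$
where the last equality holds because $e+e'\perp e-e'$.

So $b(s,t)=\Delta_s\Delta_tf(a)$ does not depend on $a$. It is symmetric, locally additive in each variable, and bounded. It is therefore the restriction of a real bilinear form. The function $f(a)-f(0)-\frac12b(a,a)$ is locally additive and bounded, hence linear.

The form $b$ vanishes on orthogonal pairs. For orthonormal $e,e'$ and $\lambda,\mu\in\mathbb C$ we obtain
$$0=b\big(\lambda(e+e'),\mu(e-e')\big)=b(\lambda e,\mu e)-b(\lambda e',\mu e').$$
Replacing $e'$ by $e^{i\theta}e'$ shows that $b$ is rotation invariant on each complex line. So on each line it is a multiple of the Euclidean product, and the multiples agree on orthogonal lines. Hence $b$ is a multiple of the Euclidean product. ∎

For a complex subspace $E\subset\mathbb C^n$ with orthogonal projection $\pi_E$, put
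$$P_{E,a}=|\pi_E(z-a)|^2,\qquad P_a=|z-a|^2 .$$

**Proposition 5.2.** *Suppose that a Darboux chart contains $B(3r)$, and put $\delta=r/10$. Then $\alpha_{P_{E,a}}=0$ on $B(\delta)$ for all $E$ and all $a\in B(\delta)$.*

*Proof.* For $|a|<r$, the ball of radius $2r$ about $a$ contains $B(r)$. The pair $(P_{E,a},P_{E^\perp,a})$ generates a torus action on this ball. Let $A_E(a)$ and $A(a)$ be the restrictions to $B(r)$ of $\alpha_{P_{E,a}}$ and $\alpha_{P_a}$. By Lemma 4.2 (1),
$$A(a)=A_E(a)+A_{E^\perp}(a).\tag{5.1}$$
Moreover $A_E(a)$ depends only on $\pi_Ea$. Indeed, if $\pi_Ea=\pi_Ea'$, the intersection of the two balls is invariant under the flow of $P_{E,a}=P_{E,a'}$ and contains $B(r)$.

*Step 1: The form of $A$.* For each test function $K$, the function $a\mapsto A(a)(K)$ is bounded, by (4.1). By (5.1) it satisfies the hypothesis of Lemma 5.1. So on $B(\delta)$ it is a quadratic polynomial with scalar Hessian. Its coefficients are fixed linear combinations of its values at finitely many points $a_1,\dots,a_J\in B(\delta)$, so they are distributions. Expanding about $z$ in real coordinates, we can write, on $B(\delta)$ and for $a\in B(\delta)$,
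$$A(a)=c_0+\sum_{i=1}^{2n}V_i\,(z-a)_i+c_2\,|z-a|^2 .\tag{5.2}$$
Here $c_0$, $V_i$, $c_2$ are distributions in $z$ that do not depend on $a$.

We will use the following standard fact. If $T$ is a distribution and $\eta$ is a test function, then the smooth functions $x\mapsto\epsilon^{-2n}\langle T,\eta((z-x)/\epsilon)\rangle$ converge to $(\int\eta)\,T$ as distributions.

Since $G_{x,\epsilon}$ commutes with $P_x$, we have
$$\langle A(x),G_{x,\epsilon}\rangle=0.\tag{5.3}$$
Insert (5.2), divide by $\epsilon^{2n}$ and let $\epsilon\to0$. This gives $c_0=0$.

*Step 2: The vanishing of $V$.* Fix $\delta'<\delta$ and a cut-off $\theta\in C_c^\infty(B(\delta))$ for $\overline{B(\delta')}$. Put $H_v=\theta\cdot\omega(v,z)$. Its Hamiltonian vector field equals $v$ on $B(\delta')$. For $|x|+\epsilon<\delta'$, Lemma 4.2 (2) gives
$$D(G_{x,\epsilon},H_v)=\Big\langle A(x),\ \epsilon^{-2}g'\big(|z-x|^2/\epsilon^2\big)\,\omega(v,z-x)\Big\rangle.\tag{5.4}$$
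Here we have subtracted the constant $\omega(v,x)$, which is allowed by Lemma 4.2 (1). By (5.2), the right hand side is smooth in $x$.

We claim that
$$-\partial_v\,\zeta(G_{x,\epsilon})=D(G_{x,\epsilon},H_v),\tag{5.5}$$
where the derivative is taken in $x$. To apply (3.3), we need convergence along a sequence instead of an ultrafilter.

Choose a countable $C^1$-dense set $\{K_i\}\subset C_c^\infty(B(\delta))$. For each $j$ choose a cut-off $\chi_j$ for $\overline{B(\delta)}$ that is radial about $a_j$ and supported in the ball of radius $2r$ about $a_j$. By a diagonal argument there is a subsequence along which
$$D_k(\chi_jP_{a_j},K_i)\to D(\chi_jP_{a_j},K_i)\qquad\text{for all }i,j.$$
Let $D'$ be the first variation given by any free ultrafilter containing this subsequence. By (4.1), it has the same distributions $A(a_j)$ on $B(\delta)$ as $D$. Step 1 applies to $D'$ as well, so it has the same $A(a)$ for all $a\in B(\delta)$. By (5.4), it takes the same value as $D$ at $(G_{x,\epsilon},H_v)$. Consequently $D_k(G_{x,\epsilon},H_v)\to D(G_{x,\epsilon},H_v)$ along the subsequence, for all $x,\epsilon,v$ as above.

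For small $v$ we have $G_{x,\epsilon}\circ\phi_{H_v}^t=G_{x-tv,\epsilon}$ for $0\le t\le1$. So (3.3) and dominated convergence give
$$\zeta(G_{x-v,\epsilon})-\zeta(G_{x,\epsilon})=\int_0^1D(G_{x-tv,\epsilon},H_v)\,dt .$$
The integrand is smooth in $x$ and $H_v$ is linear in $v$. This proves (5.5).

Now divide (5.5) by $\epsilon^{2n}$ and put $y=(z-x)/\epsilon$. By (5.2) and (5.4),
$$-\partial_vu_\epsilon(x)=\epsilon^{-2n}\sum_i\big\langle V_i,\ y_i\,g'(|y|^2)\,\omega(v,y)\big\rangle+\epsilon\cdot\epsilon^{-2n}\big\langle c_2,\ |y|^2g'(|y|^2)\,\omega(v,y)\big\rangle .$$
Integration by parts gives $\int y_iy_j\,g'(|y|^2)\,dy=-\frac12\delta_{ij}\int g(|y|^2)\,dy$. So as $\epsilon\to0$ the right hand side converges to
$$-\tfrac12\Big(\int g(|y|^2)\,dy\Big)\,\omega(v,V),\qquad V=(V_1,\dots,V_{2n}).$$
The left hand side converges to $0$ by Lemma 2.2. Since $v$ and $\delta'$ are arbitrary, $V=0$.

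*Step 3: Conclusion.* Now (5.3) reads $\langle c_2,|z-x|^2G_{x,\epsilon}\rangle=0$. Dividing by $\epsilon^{2n+2}$ and letting $\epsilon\to0$ gives $c_2=0$. Hence $A(a)=0$ on $B(\delta)$.

By (5.1), on $B(\delta)$ we then have
$$A_E(a)=A_E(\pi_Ea)=-A_{E^\perp}(\pi_Ea)=-A_{E^\perp}(0).$$
So $A_E(a)$ does not depend on $a\in B(\delta)$. Taking $a=x$ shows that it annihilates every $G_{x,\epsilon}$ supported in $B(\delta)$, since $G_{x,\epsilon}$ commutes with $P_{E,x}$. Dividing by $\epsilon^{2n}$ and letting $\epsilon\to0$ gives $A_E(a)=0$. ∎

### 5.3. Free circle orbits

Give $S^1\times\mathbb R\times\mathbb C^{n-1}$ the coordinates $(\theta,p,w)$ and the form $d\theta\wedge dp+\omega_0$. Let $O=S^1\times\{0\}\times\{0\}$.

**Proposition 5.3.** *Suppose that an open subset of $M$ is symplectically identified with an $S^1$-invariant neighborhood of $O$. Then $\alpha_p=0$ near $O$.*

*Proof.* Put $Q_b=|w-b|^2$. Apply Proposition 5.2 with $E=\{0\}\times\mathbb C^{n-1}$ in finitely many charts $(\theta-\theta_0+ip,\,w)$ centered at points of $O$. We obtain $\delta>0$ such that $\alpha_{Q_b}=0$ on $\{|p|<\delta,\ |w|<\delta\}$ for all $|b|<\delta$.

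For $|b|<\delta/4$, the pair $(p,Q_b)$ generates a torus action on $\{|p|<\delta,\ |w-b|<\delta/2\}$. By Lemma 4.2 (3),
$$\alpha_p(\{Q_b,K\})=\alpha_{Q_b}(\{p,K\})=0$$
for all $K$ supported in $\{|p|<\delta,\ |w|<\delta/4\}$. The difference $Q_b-Q_0$ is affine in $w$. Therefore
$$\alpha_p(\{\ell(w),K\})=0\tag{5.6}$$
for every real linear function $\ell$ and every $K$ supported near $O$.

Fix a non-zero $v\in\mathbb C^{n-1}$, and let $\Psi$ be the time-one map of the Hamiltonian $p\cdot\omega_0(v,w)$. It fixes $O$ pointwise and satisfies
$$p\circ\Psi=p,\qquad w\circ\Psi=w+pv .$$
So $(\theta\circ\Psi,\,p,\,w+pv)$ is another coordinate system near $O$ of the same kind, with the same function $p$. Hence (5.6) also holds with $\ell(w)$ replaced by $\ell(w+pv)=\ell(w)+\ell(v)p$.

Choose $\ell$ with $\ell(v)\ne0$ and subtract. We get $\alpha_p(\{p,K\})=0$ for all $K$ supported in a small invariant neighborhood of $O$. Every test function on this neighborhood is the sum of its $S^1$-average and a function of the form $\{p,K\}$. The average is annihilated by Lemma 4.2 (1). This finishes the proof. ∎

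### 5.4. General torus actions

We use the normal form of Marle and Guillemin–Sternberg [Ma, GS]. Let a torus $T$ act in a Hamiltonian way, and let $x$ have stabilizer $S$. The orbit of $x$ has a neighborhood modelled on $T\times_S(\mathfrak s^0\times\mathbb C^d)$, where $\mathfrak s^0$ is the annihilator of the Lie algebra of $S$, and $S$ acts on $\mathbb C^d$ through the diagonal torus $T^d$.

On this model the action extends to the $n$-dimensional torus $(T\times T^d)/S$. For the larger torus the stabilizer of $x$ is the subtorus $T^d$, which has a complement. Applying the normal form again, we obtain the model
$$T^l\times\mathbb R^l\times\mathbb C^d,\qquad l+d=n,$$
with $x\in T^l\times\{0\}\times\{0\}$. In it the components of the original moment map are affine functions of $p_1,\dots,p_l,|z_1|^2,\dots,|z_d|^2$.

**Theorem 5.4.** *Let $U\subset M$ be an open set with a Hamiltonian torus action. If $F\in C_c^\infty(M)$ is a smooth function of the moment map on $U$, then $D(F,K)=0$ for all $K\in C_c^\infty(U)$.*

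*Proof.* Let $x\in U$ and work in the model above. Near $x$ we have $\alpha_{|z_j|^2}=0$ by Proposition 5.2. We also have $\alpha_{p_i}=0$ near $x$, by Proposition 5.3 applied with a Darboux chart in the remaining $n-1$ factors.

By Lemma 4.2 (1), the flux of each component of the original moment map vanishes near $x$. Since $x$ is arbitrary, it vanishes on $U$. Now apply Lemma 4.2 (2). ∎

## §6. Proofs of the main theorems

*Proof of Theorem I.* By Proposition 2.1, $\zeta_0=\zeta-m$ is a proper quasi-integral. We apply §§3–5 to $\zeta_0$.

Let $F$ be of torus type and $H\in C_c^\infty(M)$. Decomposing $H$ by a partition of unity, we see from Theorem 5.4 that $D(F,H)=0$. This holds for every free ultrafilter, so $D_k(F,H)\to0$.

The functions $F\circ\phi_H^t$ are again of torus type. So (3.3) and dominated convergence give $\zeta_0(F\circ\phi_H^1)=\zeta_0(F)$. By iteration, (1.2) holds for finite products of such time-one maps. Every compactly supported Hamiltonian diffeomorphism is a uniform limit of such products, with supports in a fixed compact set. The theorem follows from (2.1). ∎

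*Proof of Theorem II.* Since $\mathbb R^{2n}=\mathbb C^{n-1}\times\mathbb C$, it suffices to treat $M=N\times\mathbb C$. Write points as $(x,z)$, and let $\zeta=m+\zeta_0$. Consider
$$F_a(x,z)=\chi(x)\,f(|z-a|^2),$$
where $\chi$ and $f$ are compactly supported with values in $[0,1]$. We claim that $\zeta_0(F_a)$ does not depend on $a$.

Let $\hat\chi$ be a cut-off for $\operatorname{supp}\chi$ in $N$, and $\hat f$ a cut-off for $\operatorname{supp}f$. Let $H=\hat\chi(x)h(z)$ with $h\in C_c^\infty(\mathbb C)$. We have $F_a=F'F''$ for the commuting functions
$$F'=\chi(x)\hat f(|z-a|^2),\qquad F''=\hat\chi(x)f(|z-a|^2).$$
For any first variation $D$ of $\zeta_0$, Lemma 3.2 (3) gives
$$D(F_a,H)=D(F',F''H)+D(F'',F'H).$$

The first term vanishes because $\{F',F''H\}=F''\{F',H\}=0$. Indeed, $\{\chi,\hat\chi\}=0$, and $\hat f$ is constant near $\operatorname{supp}f$.

For the second term, note that $F'H$ is supported in $U=\operatorname{int}\{\hat\chi=1\}\times\mathbb C$. On $U$ the function $F''$ equals $f(|z-a|^2)$, which is a function of the moment map of a circle action. So this term vanishes by Theorem 5.4. Thus $D_k(F_a,H)\to0$ for every $a$.

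Now choose $h$ equal to $\omega_0(v,z)$ on a large disc. Then $F_a\circ\phi_H^t=F_{a-tv}$ for $0\le t\le1$, and (3.3) proves the claim.

For every $k$ we can choose $a_1,\dots,a_k$ so that the $F_{a_i}$ have disjoint supports. Then
$$0\le k\,\zeta_0(F_0)=\zeta_0\Big(\sum_iF_{a_i}\Big)\le\zeta\Big(\sum_iF_{a_i}\Big)\le1 .$$
Hence $\zeta_0(F_0)=0$. Every $G\in C_c^\infty(M)$ satisfies $|G|\le\|G\|F_0$ for suitable $\chi$ and $f$, so $\zeta_0(G)=0$ by monotonicity. Therefore $\zeta=m$, and $m$ has total mass one. ∎

*Proof of Theorem III.* Given a Darboux ball $B$, let $G$ be a radial cut-off for $B$ supported in a slightly larger concentric ball. It is of torus type. If $B$ has $k$ pairwise disjoint Hamiltonian images, we may assume the same of $\operatorname{supp}G$. Theorem I then gives
$$k\,\zeta_0(G)\le\zeta_0(1)\le1.\tag{6.1}$$

(1) If $F$ is supported in $B$, then $|F|\le\|F\|G$. So $|\zeta_0(F)|\le\|F\|/k$ by (6.1).

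(2) Here $\zeta(G)=1=m(1)+\zeta_0(1)$, which forces $\zeta_0(G)=\zeta_0(1)$. By (6.1) with $k=2$ we get $\zeta_0(1)=0$, and so $\zeta_0=0$.

(3) For every $F$ we have
$$m\big((F-\zeta(F))^2\big)\le\zeta\big((F-\zeta(F))^2\big)=0 .$$
If $m\ne0$, it follows that $\zeta$ is evaluation at any point of $\operatorname{supp}m$. So $m=0$, and $\zeta$ itself satisfies (1.2).

Let $G$ be any function of torus type whose support is displaced by $\phi$, and put $G'=G\circ\phi$. Then $G$ and $G'$ have disjoint supports, so
$$(\zeta(G)+\zeta(G'))^2=\zeta(G^2+G'^2)=\zeta(G)^2+\zeta(G')^2 .$$
Since $\zeta(G')=\zeta(G)$, this gives $\zeta(G)=0$. Taking for $G$ the radial cut-off above proves (3).

(4) The functional $f\mapsto\zeta(f\circ\mu)$ is linear and positive, so it is a probability measure on the moment polytope. It has zero variance, so it is the Dirac measure at a point $y$. By (1.2), $\zeta(f\circ\mu\circ\phi)=f(y)$.

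If $\mu^{-1}(y)$ were displaceable, some $f\circ\mu$ with $f(y)=1$ would have displaceable support. This contradicts the previous paragraph. On $\mathbb CP^n$, every fiber other than the one over the barycenter is displaced by a permutation of the homogeneous coordinates. The quasi-state (1.1) is Hamiltonian invariant and also selects the barycenter [EP2]. ∎

## §7. Remarks on the hypotheses

Theorem II fails for $n=1$, by the examples of Aarnes. It also fails, in every dimension, if $\mathbb R^{2n}$ is replaced by an open ball. Indeed, restrict (1.1) from $\mathbb CP^n$ to the ball $\mathbb CP^n\setminus\mathbb CP^{n-1}$. The result is a quasi-state that vanishes on functions with small support, so it is not a measure.

In Theorem III (3), absence of dispersion cannot simply be replaced by the condition $m=0$. The functionals of Polterovich and Shelukhin [PS] on certain products of two spheres give positive weight to displaceable Lagrangian tori. So the vanishing on displaceable supports of torus type, used in (3) and (4), does not extend to all proper quasi-states.

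The assumption that $F$ is of torus type enters through the supply of functions commuting with $F$. A Hamiltonian with chaotic flow may have no non-trivial first integrals, and then Lemma 4.2 (3) has no counterpart. On $N\times\mathbb C$ this causes no loss, since monotonicity reduces everything to functions invariant under a circle action. On a closed manifold of dimension at least four, we leave open whether $\zeta-m$ is Hamiltonian invariant on all smooth functions.
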